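\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\rI}{\mathrm{I}}
\newcommand{\rII}{\mathrm{II}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{Nagata's conjecture and smooth curves in $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

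\begin{abstract}
We prove the analogue of Nagata's conjecture for an arbitrary smooth
curve in $\PP^3$: the Waldschmidt constant of sufficiently many very
general translates is the number predicted by counting conditions. The
proof degenerates $\PP^3$ to a union of two $\PP^2$-bundles. We deduce
that the corresponding divisor class on the blowup is nef. It spans an
irrational ray on the boundary of the nef cone.
\end{abstract}

\maketitle

\section{Introduction}

Nagata's conjecture \cite{Nag1959} predicts the least degree of a plane
curve with high multiplicity at many very general points. The question
makes sense for any reduced subscheme $Z\subset\PP^n$: one asks for the
\emph{Waldschmidt constant} $\widehat\alpha(Z)$, the infimum of $D/m$
over all hypersurfaces of degree $D$ with multiplicity at least $m\ge1$
along $Z$. For points, the conjecture and its extension to sufficiently
many points on any polarized variety were recently proved by OpenAI
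\cite{OAI2026a,OAI2026b,OAI2026c} (see also Tevelev \cite{Tev2026} and
Ito \cite{Ito2026}). For curves, the problem was posed by
Guardo--Harbourne--Van Tuyl \cite[Conjecture 5.5]{GHV2013} and
Dumnicki--Harbourne--Szemberg--Tutaj-Gasi\'nska
\cite[Conjecture C]{DHST2014}. They conjectured that the Waldschmidt
constant of $s\gg0$ very general lines in $\PP^3$ is the largest root of
$x^3-3sx+2s$, which is about $\sqrt{3s}$. Values for a few lines can be
found in \cite{DHST2014,DHRST2019}, and Dumnicki--Zaman
Fashami--Szpond--Tutaj-Gasi\'nska \cite{DFST2018} proved the lower bound
$\lfloor\sqrt{2.5s}\rfloor$ for $s>10$. Upper bounds for more general
subschemes are studied in \cite{DFT2016}. Here we determine the constant
for many copies of any smooth space curve.

More precisely, let $C\subset\PP^3$ be a smooth connected curve of degree
$e$ and genus $g$. Its normal bundle has degree $\nu=4e+2g-2$. A
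\emph{translate} of $C$ is its image under an automorphism of $\PP^3$.
Counting conditions shows that the Waldschmidt constant of $s\gg0$
disjoint translates is at most the largest real number $t$ with
\begin{equation}\label{eq:t}
   t^3=s(3et-\nu).
\end{equation}
Our first result says that this bound is attained.

\begin{thm}\label{thm:main1}
There is an integer $s_0$, depending only on $e$, such that the following
holds for $s\ge s_0$ and very general translates $C_1,\dots,C_s$ of $C$.
\begin{enumerate}
   \item[(i)] A surface of degree $D$ with multiplicity at least $m$
   along every $C_i$ satisfies $D\ge tm$.
   \item[(ii)] We have $\widehat\alpha(C_1\cup\dots\cup C_s)=t$.
\end{enumerate}
\end{thm}

By semicontinuity the same holds for $s$ very general members of any
component of the Hilbert scheme of smooth connected space curves. The
case $e=1$ is the conjecture on lines quoted above. We make no attempt to
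estimate $s_0$.

The standard way to prove such a bound is to put the curves on auxiliary
surfaces and show that these split off, as in \cite[Section 4]{DHST2014}
and \cite{DFST2018}. This is sharp only if the surfaces satisfy exact
numerical identities, which the irrationality of $t$ rules out. We
therefore degenerate $\PP^3$ to two $\PP^2$-bundles, and degenerate each
bundle further using \emph{real} weights. The weights are constrained only
by the semistability of a parabolic bundle, which holds on an open set, so
they can be adjusted to make the identities hold. For a line this reduces
the problem to points on ruled surfaces. A curve of higher degree meets
the surfaces in sets of points that cannot be moved independently, and its
apparent double points impose further conditions. A good part of the proof
deals with these two facts.

Next we describe the consequences for the blowup.

\begin{notn}
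Let $X\to\PP^3$ be the blowup along $C_1,\dots,C_s$. Write $H$ for the
pullback of a plane, $E_i$ for the exceptional divisors and $E=\sum E_i$.
\end{notn}

\begin{thm}\label{thm:main2}
For $s\gg0$ and very general translates:
\begin{itemize}
   \item[(a)] The class $tH-E$ is nef, and $(tH-E)^3=0$.
   \item[(b)] A surface of degree $D$ with multiplicity $m_i$ along $C_i$
   satisfies $sD\ge t\sum m_i$.
   \item[(c)] The number $t$ has degree three over $\mathbb Q$, and the
   nef cone of $X$ is not rational polyhedral.
\end{itemize}
\end{thm}

Section \ref{sec:prelim} sets up the degenerations. In Section
\ref{sec:points} we prove Nagata type inequalities on ruled surfaces, and
in Section \ref{sec:nodes} we extend them to cover apparent double points.
Section \ref{sec:bundle} treats curves in the fibers of a $\PP^2$-bundle.
Both theorems are then proved in Section \ref{sec:blowup}.

The ground field is $\CC$. \emph{Very general} means outside a countable
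union of proper closed subsets. Implied constants depend only on $e$,
unless $s$ has been fixed.

\section{Preliminaries}\label{sec:prelim}

We fix a language for degenerations of projective bundles over a line and
recall some facts about projections of space curves.

\subsection{Forms, weights and specialization}

Let $r$ be $1$ or $2$. A \emph{form} of degree $d\ge0$ on
$\Aff^1\times\PP^r$ is a nonzero polynomial $F(y,X_0,\dots,X_r)$ which is
homogeneous of degree $d$ in the $X_j$. A \emph{weight} is a vector
$w\in\RR^{r+1}$ with sum zero. We put
\begin{equation*}
   \deg_wF=\max\{\,j+\langle w,\alpha\rangle :
   y^jX^\alpha\text{ occurs in }F\,\}.
\end{equation*}
This is additive on products. For $r=1$ we write $w=(-\tau/2,\tau/2)$,
call $\tau$ the \emph{tilt}, and use the notation $\deg_\tau$ and
$x=X_1/X_0$.

We impose two kinds of vanishing conditions: multiplicity at least $m$
along a subvariety, and membership in $\I_Z^m$ for a finite local complete
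intersection $Z$. In a flat family over an irreducible variety, both are
closed conditions on the pair consisting of the parameter and the form.
For the second kind this holds because $\OO/\I_Z^m$ is flat. Forms of
bounded degrees make up a projective variety, so an inequality between
degrees and orders of vanishing fails on a countable union of closed sets
of parameters. Hence:

\begin{itemize}
   \item[(S)] If such an inequality holds for all forms at one parameter
   value, defined over $\CC$ or over an extension field, then it holds at
   a very general complex parameter value.
\end{itemize}

Let $\KK$ be the field of Hahn series in $\eps$ with complex coefficients
and real exponents. The \emph{reduction} of a form over $\KK$ is obtained
by dividing by a coefficient of least valuation and discarding positive
powers of $\eps$. By closedness, the reduction satisfies the limits of the
vanishing conditions satisfied by the form.

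\subsection{Markings}

Fix a weight $w$. A \emph{marking} consists of finitely many distinct
points $y_i\in\CC$, each with a basis $X^{(i)}$ of the constant linear
forms and a weight $w^{(i)}$. Let $\ord_iF$ be the minimum of
$j+\langle w^{(i)},\alpha\rangle$ over the monomials
$(y-y_i)^j(X^{(i)})^\alpha$ occurring in $F$, and put
\begin{equation*}
   \hgt F=\deg_wF-\sum_i\ord_iF.
\end{equation*}
The $i$th \emph{chart} is the coordinate system $(y',X')$ over $\KK$
given by
\begin{equation*}
   y=y_i+\eps y',\qquad X^{(i)}_j=\eps^{w^{(i)}_j}X'_j.
\end{equation*}

\begin{lem}\label{lem:glue}
Let $F$ be a form over $\KK$, with reduction $F_0$ in the original
coordinates and reduction $F_i$ in the $i$th chart. Then
\begin{equation*}
   \deg_wF\ge\hgt F_0+\sum_i\deg_{w^{(i)}}F_i.
\end{equation*}
\end{lem}

\begin{proof}
Write $F=\sum c_{j\alpha}(y-y_i)^j(X^{(i)})^\alpha$. The function
\begin{equation*}
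   \theta\longmapsto\min_{j,\alpha}\big(\operatorname{val}c_{j\alpha}
   +\theta(j+\langle w^{(i)},\alpha\rangle)\big)
\end{equation*}
is concave. Its right derivative at $0$ is $\ord_iF_0$ and its left
derivative at $1$ is $\deg_{w^{(i)}}F_i$. So
$\ord_iF_0\ge\deg_{w^{(i)}}F_i$. Also $\deg_wF\ge\deg_wF_0$.
\end{proof}

A marking is \emph{semistable} if $\hgt F\ge0$ for all complex forms $F$.

\begin{exam}\label{ex:toric}
Call a marking \emph{diagonal} if every $X^{(i)}$ is the standard basis. A
diagonal marking with $\sum w^{(i)}=w$ is semistable, as one sees by
looking at the coefficient of any one monomial $X^\alpha$. For such
markings Lemma \ref{lem:glue} is a version of Dumnicki's method of cutting
diagrams \cite{Dum2007}.
\end{exam}

The markings in the next lemma stay semistable when the weights are
perturbed.

\begin{lem}\label{lem:root}
A marking by three points with general bases is semistable in each of the
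following cases.
\begin{enumerate}
   \item $r=1$, $|\tau|\le1/5$, and the three tilts lie in $[2/5,3/5]$.
   \item $r=2$, $w=\frac13(-2,1,1)$, and each $w^{(i)}$ is within $1/400$
   of $\frac1{18}(-8,1,7)$ in every coordinate.
\end{enumerate}
\end{lem}

\begin{proof}
The genericity conditions below do not depend on the weights, so by
continuity we may assume the weights rational. We use the usual passage
from parabolic bundles \cite{MS1980} to bundles on a cover.

Let $V$ be the space of linear forms over $\CC(y)$. Each point of $\PP^1$
gives a valuation $v$ on $\operatorname{Sym}V$: it is $\ord_i$ at $y_i$,
it is $-\deg_w$ at infinity, and it is the order of vanishing elsewhere.
Each is monomial in some basis, so it also defines a valuation on
$\bigwedge^2V$. Choose a Galois cover of $\PP^1$ whose ramification
indices over the $y_i$ and $\infty$ are divisible by the denominators of
the weights. On the cover, the lattices $\{v\ge0\}$ define a vector bundle
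$\mathcal V$ of degree zero. Suppose that
\begin{equation}\label{eq:ss}
   \textstyle\sum_vv(\lambda)\le0\quad\text{for all nonzero }
   \lambda\in V\text{ and }\lambda\in\bigwedge^rV.
\end{equation}
The maximal destabilizing subbundle of $\mathcal V$ is Galois invariant,
so \eqref{eq:ss} implies that $\mathcal V$ is semistable. In
characteristic zero, symmetric powers of semistable bundles on a curve are
semistable \cite[Corollary 6.4.14]{Laz2004}. Thus
$\hgt F\ge-\sum_vv(F)\ge0$ for all forms $F$.

To check \eqref{eq:ss}, scale $\lambda$ to have coprime polynomial
coefficients $f_j$. The entries of $w^{(i)}$ differ by less than $1$, so
$\ord_i\lambda$ depends only on the position of $\lambda(y_i)$ relative to
the flag given by $X^{(i)}$. If this position has codimension $c_i$, then
$\ord_i\lambda$ is the $(c_i+1)$th smallest weight. For general flags,
$\sum c_i$ is at most the dimension of the projective space in which
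$\lambda$ varies.

In case (1) let $n=\max\deg f_j$. If $n=0$ then $\sum c_i\le1$, and
$2\sum v(\lambda)\le\frac35-\frac45+\frac15=0$. If $n\ge1$ then
$2\sum v(\lambda)\le\frac95+\frac15-2n\le0$.

In case (2) first take $w^{(i)}=\frac1{18}(-8,1,7)$. For $\lambda\in V$
put $n=\max(\deg f_0-1,\deg f_1,\deg f_2)$. The value at infinity is
$-n-\frac13$, and $\sum c_i\le3n+3$. For $n=-1$, $n=0$ and $n\ge1$ we find
that $\sum v(\lambda)$ is at most, respectively,
\begin{equation*}
   -\tfrac{24}{18}+\tfrac23,\qquad\tfrac3{18}-\tfrac13,\qquad
   \tfrac{21}{18}-\tfrac43.
\end{equation*}
On $\bigwedge^2V\cong V^\vee$ all weights change sign. Put
$n=\max(\deg f_0+1,\deg f_1,\deg f_2)$. The value at infinity is
$\frac13-n$, and $\sum c_i\le3n+1$. For $n=0$, $n=1$ and $n\ge2$ the
bounds are
\begin{equation*}
   -\tfrac{15}{18}+\tfrac13,\qquad\tfrac9{18}-\tfrac23,\qquad
   \tfrac{24}{18}-\tfrac53.
\end{equation*}
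All six numbers are at most $-1/6$. Perturbing the weights changes them by
at most $3/400$.
\end{proof}

\subsection{Projections of $C$}\label{sec:proj}

Call a point $o\in\PP^3\setminus C$ \emph{nodal} if projection from $o$
maps $C$ birationally onto a plane curve with only nodes. A general point
is nodal \cite[IV.3.10]{Har1977}, and the number of nodes is
\begin{equation*}
   \delta=\tfrac12(e-1)(e-2)-g.
\end{equation*}
Let $\mathcal N(o)\subset C$ be the set of the $2\delta$ preimages of the
nodes.

Fix general coordinates $z_0,\dots,z_3$. Let $\Lambda$ be the line
$z_0=z_1=0$, with an affine coordinate, and let
$\pi=(z_0:z_1)\colon C\to\PP^1$. This is a simply branched cover of degree
$e$, so its monodromy is the full symmetric group. Hence, if $\delta>0$,
the curve
\begin{equation*}
   \Sigma=\overline{\{(z,z') : z\ne z',\ \pi(z)=\pi(z')\}}
   \subset C\times C
\end{equation*}
is irreducible. It has degree $e-1$ over the first factor. Intersecting
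the secant line through $z$ and $z'$ with $\Lambda$ gives a rational map
$\Sigma\to\Lambda$ of degree $2\delta$. The fiber over a general
$o\in\Lambda$ projects bijectively onto $\mathcal N(o)$.

\section{Points on ruled surfaces}\label{sec:points}

On the blowup of $\PP^1\times\PP^1$ at $n$ points, the class of bidegree
$(a,n/2a)$ with all multiplicities one has square zero. Its nefness is a
linear inequality for curves, to which every point contributes separately.
We need this inequality in the presence of a tilt, and for points lying on
a section of small degree. Throughout the section $r=1$, and we put
\begin{equation*}
   \psi_a(m,d)=\frac ma-\frac d{2a^2}.
\end{equation*}

\subsection{Statement}

\begin{defn}
A tuple of finite local complete intersections
$Z_i\subset\Aff^1\times\PP^1$ is \emph{$(a,\tau)$-good} if every form $F$
of degree $d$ lying in all the ideals $\I_{Z_i}^{m_i}$ satisfies
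\begin{equation*}
   \deg_\tau F\ge\sum_i\operatorname{length}(Z_i)\,\psi_a(m_i,d).
\end{equation*}
\end{defn}

Exchanging $X_0$ and $X_1$ changes the sign of $\tau$. If we place
$(a,\tau_i)$-good tuples in the charts of a semistable marking, Lemma
\ref{lem:glue} shows that together they form an $(a,\tau)$-good tuple over
$\KK$. We refer to this, followed by (S), as \emph{gluing}. By Example
\ref{ex:toric} we may always glue when $\tau=\sum\tau_i$. Points that lie
in a common fiber $y=c$ may be kept in a common fiber.

\begin{pro}\label{pro:surface}
\leavevmode
\begin{itemize}
   \item[(a)] There is a constant $a_0\ge2$ with the following property.
   If $a\ge a_0$, $k\ge a_0a$ and $|\tau|\le\frac56k/a^2$, then there is
   an $(a,\tau)$-good tuple of $k$ points contained in at most
   $\frac32k/a$ fibers.
   \item[(b)] Fix an integer $e\ge1$ and a real number $c>0$, and let
   $\mu$ be sufficiently large. If $c\mu^2\le q\le\mu^2$ and
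   $|\tau|\le\frac45eq/\mu^2$, then there are a polynomial $P(y)$ of
   degree $q$ and a linear form $\lambda$ of degree at most
   $\frac32q/\mu$ in $y$, such that the scheme $P=\lambda^e=0$ is finite,
   of length $eq$, and $(\mu,\tau)$-good.
\end{itemize}
\end{pro}

\subsection{A nodal cubic}

The proof of the first lemma follows the method of \cite{OAI2026b}: the
two branches of a nodal curve supply a real parameter, and exponents are
then compressed along a lattice direction. We include the argument because
we need real polarizations.

\begin{lem}\label{lem:nodal}
Let $a\ge2$ and let $n$ be an integer with $\tau=3-n/a^2\in[0,1]$. Then
$n$ very general points are $(a,\tau)$-good.
\end{lem}

\begin{proof}
Put $\rho=a/2\ge1$ and $L=12-4\tau$, so that $n=\rho^2L$. Fix $d$ and $h$,
and let $U$ be spanned by the monomials $x^\alpha y^\beta$ with
$\alpha\le d$ and $\beta+\tau\alpha\le h$. Its nonzero elements are the
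forms of degree $d$ with $\deg_\tau\le h-\tau d/2$. With
$J=2h+(3-2\tau)d$, the required inequality reads $\sum m_i\le\rho J$. So
fix multiplicities with $\sum m_i>\rho J$. It suffices to find $n$ points
at which no nonzero element of $U$ has these multiplicities.

Write $\rho L=j+L_-$ with $j\in\ZZ$ and $0<L_-\le1$, and put $L_+=L-L_-$.
Then $j\ge L_+>0$.

\emph{Exponents at the node.} The cubic $Q=x^2-y^2(1+y)$ equals $\xi\eta$
in suitable analytic coordinates at the origin. It is parametrized by
$y=z^2-1$, $x=z(z^2-1)$. Write a nonzero $F\in U$ as $Q^iG$ with
$Q\nmid G$. The restriction of $G$ to the cubic has degree in $z$ at most
\begin{equation*}
   2(h-3i)+(3-2\tau)(d-2i)=J-iL.
\end{equation*}
This bounds the sum of the orders of $G$ on the two branches. Give $\xi$
and $\eta$ the weights $1/L_+$ and $1/L_-$. Then $G$ has weighted order at
most $J/L-i$. Since $1/L_++1/L_-\ge1$, every monomial
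$\xi^\alpha\eta^\beta$ in the initial form of $F$ satisfies
\begin{equation}\label{eq:triangle}
   k+L_+l\le L_+J/L,\qquad -k+L_-l\le L_-J/L,
\end{equation}
where $k=\alpha-\beta$ and $l=\min(\alpha,\beta)$. Choose a basis of $U$
with linearly independent initial forms. Under weighted rescaling of $\xi$
and $\eta$ it converges, after normalization, to these initial forms. So
we may replace $U$ by the span of all monomials satisfying
\eqref{eq:triangle}.

\emph{Compression.} Use the coordinates $\xi\ne0$ and $u=\xi\eta-1$. For
fixed $k$, the monomials in question span $\xi^k(1+u)^{\max(-k,0)}$ times
the polynomials in $u$ whose degree $l$ satisfies \eqref{eq:triangle}.
Rescaling $u$, we may replace $U$ by the span of the $\xi^ku^l$ with
$l\ge0$ satisfying \eqref{eq:triangle}.

\emph{The points.} Choose $n$ distinct points on the curve $u=\xi^j$ with
$\xi\ne0$. For a nonzero $F\in\CC[\xi^{\pm1},u]$ put
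\begin{equation*}
   W(F)=\max(k+L_+l)+\max(-k+L_-l),
\end{equation*}
the maxima being taken over its monomials. This is additive on products,
it is at most $J$ on $U$, and $W(u-\xi^j)=\rho L$. Write
$F=(u-\xi^j)^iG$ with $G(\xi,\xi^j)\ne0$. All monomials of $G$ have
$0\le l\le W(G)/L$. Hence the exponents $k+jl$ of $G(\xi,\xi^j)$ lie in an
interval of length $W(G)+(j-L_+)W(G)/L=\rho W(G)$. If $F\in U$ has the
given multiplicities, counting zeros gives
\begin{equation*}
   \textstyle\big(\sum m_\bullet\big)-ni\le\rho(J-i\rho L)=\rho J-ni,
\end{equation*}
a contradiction.
\end{proof}

\begin{lem}\label{lem:fat}
If $\frac{10}3\le a\le8$, $n\ge500^2$ and $|\tau|\le100$, then $n$ very
general points are $(a,\tau)$-good.
\end{lem}

\begin{proof}
The interval $[2.4a^2,2.6a^2]$ contains consecutive integers $n'$ and
$n'+1$. For these, the tilt in Lemma \ref{lem:nodal} lies in $[2/5,3/5]$.
Gluing by Lemma \ref{lem:root}(1) gives good tuples of $3n'$ and of
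$3n'+1\le500$ points, for any tilt of absolute value at most $1/5$. Now
$n$ is a sum of at least $500$ such numbers, and we glue again.
\end{proof}

\subsection{Covers and elementary transformations}

\begin{lem}\label{lem:cover}
If $n$ very general points are $(a,\tau)$-good, their preimages under
$x\mapsto x^\ell$ form an $(\ell a,\tau/\ell)$-good tuple of $n\ell$
points in $n$ fibers.
\end{lem}

\begin{proof}
Given $F$, define $\widehat F$ by
$\widehat F(y,X_0^\ell,X_1^\ell)=\prod_{\zeta^\ell=1}F(y,X_0,\zeta X_1)$.
It has the same degree as $F$, and
$\deg_\tau\widehat F=\ell\deg_{\tau/\ell}F$. Its multiplicity at one of
the $n$ points is the sum of the multiplicities of $F$ at the preimages.
Divide the inequality for $\widehat F$ by $\ell$.
\end{proof}

Points in $b$ fibers are limits of points on a section of degree $b$.
Indeed, if the fibers lie over $y_1,\dots,y_b$, consider the graph
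\begin{equation}\label{eq:graph}
   x=1+\sum_{j=1}^b\frac\theta{y-y_j}.
\end{equation}
For $x_0\ne1,\infty$, its point over $y_j+\theta/(x_0-1)$ tends to
$(y_j,x_0)$ as $\theta\to0$.

\begin{lem}\label{lem:thin}
There is a constant $n_0$ such that $n\ge n_0$ very general points are
$(a,\tau)$-good whenever $1.01\le a\le1.02$ and $|\tau|\le\frac56n$.
\end{lem}

\begin{proof}
Assume $\tau\ge0$ and write $n-\tau=2p+\tau'$ with $p\in\ZZ$ and
$0\le\tau'<2$. Put $a'=a/(a-1)\in[51,101]$. For large $n$ we can write
$n=13n_1+14n_2$ with $n_1,n_2\ge500^2$, and $n/13\le p$. Lemmas
\ref{lem:fat} and \ref{lem:cover}, with $\ell=13,14$, and gluing give an
$(a',\tau')$-good tuple of $n$ points in at most $p$ fibers. By
\eqref{eq:graph} and (S) there is such a good tuple on a section
$\lambda=PY_0+QY_1=0$, with $P,Q$ coprime of degree $p$, lying over
distinct values $c_1,\dots,c_n$ of $y$.

Solve $PQ_1-QP_1=\prod(y-c_i)$ with $\deg Q_1<p$ and $\deg P_1\le n-p$,
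and put $\lambda_1=P_1Y_0+Q_1Y_1$. Then
\begin{equation*}
   \deg_{\tau'}\lambda\le\tfrac12(n-\tau),\qquad
   \deg_{\tau'}\lambda_1\le\tfrac12(n+\tau),
\end{equation*}
and $\lambda_1\equiv x_i\lambda$ modulo $y-c_i$ for some $x_i\in\CC$. We
claim that the points $(c_i,x_i)$ are $(a,\tau)$-good. Let $F$ have degree
$d$ and multiplicities $m_i$ at these points. Then
$F(y,\lambda,\lambda_1)$ is divisible by $\prod(y-c_i)^{m_i}$, and the
quotient has multiplicity at least $d-m_i$ at the point
$y-c_i=\lambda=0$. Therefore
\begin{equation*}
   \deg_\tau F+\tfrac12nd-\sum m_i\ge\sum\psi_{a'}(d-m_i,d).
\end{equation*}
The claim follows from $m-\frac12d+\psi_{a'}(d-m,d)=\psi_a(m,d)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:surface}(a)]
Let $n=\lfloor1.015\,k/a\rfloor$ and write $k=n\ell+k'$ with
$|k'|\le n/2$. If $a_0$ is large, then $n\ge6n_0$, and
$a/(\ell+j)\in[1.01,1.02]$ for $j=-1,0,1$. Put
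\begin{equation*}
   k_{\pm1}=n_0+\max(\pm k',0),\qquad k_0=n-k_1-k_{-1}\ge n_0,
\end{equation*}
so that $k=\sum k_j(\ell+j)$. Let $\tau_j=\tau k_j(\ell+j)/k$. Then
$|(\ell+j)\tau_j|\le\frac56k_j$. Lemmas \ref{lem:thin} and
\ref{lem:cover} give an $(a,\tau_j)$-good tuple of $k_j(\ell+j)$ points in
$k_j$ fibers. Glue the three tuples.
\end{proof}

\subsection{Points on a fixed curve}

We shall also impose conditions outside the charts, on the form $F_0$ of
Lemma \ref{lem:glue}. For use in the next section we allow a cover
$\pi'\colon C'\to\PP^1$ of degree $n$, with $C'$ smooth and connected.

Fix a diagonal marking and put
\begin{equation*}
   \eta=\tau-\sum\tau_i,\qquad T=|\tau|+\sum|\tau_i|.
\end{equation*}
For an effective divisor $\Delta$ on $\Aff^1\times C'$, let $d(\Delta)$
and $h(\Delta)$ be its degrees over $\Aff^1$ and over $C'$. Its
pushforward to $\Aff^1\times\PP^1$ is defined by a form of degree
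$d(\Delta)$, whose degree in $y$ is $nh(\Delta)$. Let $\hgt\Delta$ be the
value of $\hgt$ on that form.

Let $\Gamma$ be an irreducible curve dominating $\Aff^1$. Assume that its
closure avoids $X_0X_1=0$ over $y=\infty$ and over every $y_i$ with
$\tau_i\ne0$. Choose $k$ distinct points of $\Gamma$ at which
$\Gamma\to\Aff^1$ is \'etale, away from $X_0=0$ and from the marked
fibers. Fix an integer $\gamma\ge1$. At the $j$th point, let $v_j$ be the
monomial valuation with value $1$ on the equation of the fiber and value
$1/\gamma$ on the equation of $\Gamma$.

\begin{lem}\label{lem:curve}
Suppose that $n\mu\ge\gamma d(\Gamma)$ and
\begin{equation}\label{eq:null}
   \eta=\frac{\gamma k}{n\mu^2},\qquad
   nh(\Gamma)+\tfrac12(T+\eta)d(\Gamma)=\frac k\mu.
\end{equation}
Then every effective divisor $\Delta$ satisfies
\begin{equation*}
   \hgt\Delta\ge\frac\gamma\mu\sum_jv_j(\Delta)-\frac\eta2d(\Delta).
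\end{equation*}
\end{lem}

\begin{proof}
Both sides are additive, so let $\Delta$ be irreducible, and write
$d=d(\Delta)$. For a marked fiber both sides vanish. For another fiber the
left side is $n$ and the right side is at most $\gamma d(\Gamma)/\mu$. For
a component of $X_0=0$ both sides equal $-\eta/2$. The assumption on the
closure of $\Gamma$ gives
\begin{equation*}
   \hgt\Gamma=nh(\Gamma)+\tfrac12Td(\Gamma)
   =\frac k\mu-\frac\eta2d(\Gamma),
\end{equation*}
so equality holds for $\Delta=\Gamma$ as well.

In the remaining case, the equation of the pushforward is divisible
neither by $X_0$ nor by any $y-y_i$. Its coefficient of $X_1^d$ shows that
$\hgt\Delta\ge\eta d/2$. Moreover $\ord_i\le|\tau_i|d/2$, so
$\hgt\Delta\ge nh(\Delta)-Td/2$. Intersecting with $\Gamma$ on
$\PP^1\times C'$ we get
\begin{equation*}
   n\sum v_j(\Delta)\le n\big(d\,h(\Gamma)+h(\Delta)d(\Gamma)\big)
   \le d\hgt\Gamma+d(\Gamma)\hgt\Delta.
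\end{equation*}
Multiply this by $\gamma/n$, and add $\mu-\gamma d(\Gamma)/n$ times the
inequality $\eta d/2\le\hgt\Delta$. By \eqref{eq:null} the result is
$\gamma\sum v_j(\Delta)-\mu\eta d/2\le\mu\hgt\Delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:surface}(b)]
Assume $\tau\ge0$ and put $a=\mu/e$. Choose an integer $k\equiv q$ modulo
$e$ with $\mu\tau\le k\le\mu\tau+e$. Take a diagonal marking by two
points, with tilts
\begin{equation*}
   \tau_1=k/\mu-ek/\mu^2,\qquad\tau_2=\tau-k/\mu.
\end{equation*}
Then \eqref{eq:null} holds for $C'=\PP^1$, $n=1$, $\gamma=e$ and
$\Gamma=\{x=1\}$. Let $P_0(y)$ have $k$ distinct unmarked roots. Lemma
\ref{lem:curve} gives $\hgt F\ge ek\,\psi_\mu(m,d)$ for every $F$ of
degree $d$ in $(P_0,(x-1)^e)^m$.

Write $(q-k)/e=k_1+k_2$ with $k_2=\lceil a_0a\rceil$. For large $\mu$ we
have $|\tau_i|\le\frac56k_i/a^2$, so part (a) gives $(a,\tau_i)$-good
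tuples of $k_i$ points. Place them in the two charts. Note that
$\psi_a(em,d)=e^2\psi_\mu(m,d)$. By Lemma \ref{lem:glue} and (S) we obtain
$k_1+k_2$ points, very general in at most $\frac32q/\mu$ fibers, such that
\begin{equation*}
   \deg_\tau F\ge eq\,\psi_\mu(m,d)
\end{equation*}
whenever $F$ has multiplicity at least $em$ at these points and lies in
$(P_0,(x-1)^e)^m$.

Now move the points onto the graph \eqref{eq:graph}, with equation
$\lambda=0$, and replace $(P_0,(x-1)^e)$ by $(P_0,\lambda^e)$. The
inequality persists for very general $\theta$. If the points lie over the
values $c_i$, the polynomial $P=P_0\prod(y-c_i)^e$ is as required.
\end{proof}

\section{Apparent double points}\label{sec:nodes}

A family of plane projections of $C$ sweeps out a surface parametrized by
$\Aff^1\times C$. This section provides the inequality needed on that
surface. For nonzero $F\in H^0(C,\OO_C(d))[y]$, let $\Nm F$ be its norm
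under $\pi$, a form of degree $ed$. A bound on $\deg_\tau\Nm F$ is a
closed condition which bounds the degree of $F$ in $y$, so (S) applies.

\begin{pro}\label{pro:nodes}
Let $N\in\{1000,1001\}$ and let $\mu$ be sufficiently large. Suppose that
$0.44\le eNq/\mu^2\le0.45$ and $|\tau|\le0.18$. Then there exist
\begin{itemize}
   \item a map $\varphi\colon\PP^1\to\Lambda$ of degree at most
   $q/\mu-1$, and distinct $c_1,\dots,c_q\in\CC$ such that all
   $\varphi(c_i)$ are nodal,
   \item finite schemes $Z_\alpha=\{P_\alpha=\lambda_\alpha^e=0\}$ for
   $2\le\alpha\le N$, with degrees as in Proposition
   \ref{pro:surface}(b),
\end{itemize}
with the following property. If $F$ has multiplicity at least $m_1$ at all
points of the sets $\{c_i\}\times\mathcal N(\varphi(c_i))$ and lies in all
the ideals $\pi^*\I_{Z_\alpha}^{m_\alpha}$, then
\begin{equation*}
   \deg_\tau\Nm F\ge2\delta q\,\psi_\mu(m_1,d)
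   +e^2q\sum_{\alpha\ge2}\psi_\mu(m_\alpha,d).
\end{equation*}
\end{pro}

Most of the sets $\mathcal N(\varphi(c_i))$ will be handled by Lemma
\ref{lem:curve}. The equations \eqref{eq:null} restrict their number, and
the next lemma takes care of the rest.

\begin{lem}\label{lem:rest}
Suppose $\delta>0$, and let $a=e\mu/2\delta\ge a_0$ and $k\ge a_0a$. There
are a map $R\colon\PP^1\to\Lambda$ of degree at most $\frac32k/a$ and
values $c_1,\dots,c_k$, with all $R(c_i)$ nodal, such that
\begin{equation*}
   e\deg_yF\ge2\delta k\,\psi_\mu(m,d)
\end{equation*}
whenever $F$ has multiplicity at least $m$ on all
$\{c_i\}\times\mathcal N(R(c_i))$.
\end{lem}

\begin{proof}
By Proposition \ref{pro:surface}(a) and \eqref{eq:graph}, there is an
$(a,0)$-good tuple of points $(c_i,R_0(c_i))\in\CC^2$, with $R_0$ a
rational function of degree at most $\frac32k/a$. Let $o\in\Lambda$ be
general. Through the curve $\Sigma$ of Section \ref{sec:proj}, the
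coordinate of $\Lambda$ is a local coordinate on $C$ at each of the
$2\delta$ points of $\mathcal N(o)$. Take $R=o+\eps R_0$, and let $F$ be
defined over $\KK$.

Expand $F$ at the $j$th point of $\mathcal N(o)$, substitute $o+\eps x$
for the coordinate, and reduce. We obtain a polynomial in $x$ and $y$, of
some degree $d_j$ in $x$, with multiplicity at least $m$ at the points
$(c_i,R_0(c_i))$. Hence $\deg_yF\ge k\psi_a(m,d_j)$. By concavity, as in
Lemma \ref{lem:glue}, the reduction of $F$ itself vanishes to order at
least $d_j$ at the $j$th point. So $\sum d_j\le ed$. Averaging over $j$
gives the inequality over $\KK$, and we conclude by (S).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:nodes}]
Put $u=\frac45eq/\mu^2$. Then $u<0.001$ and $(N-1)u>0.35$. We use a
diagonal marking with points $y_2,\dots,y_N$ and tilts
$|\tau_\alpha|\le u$. In the chart at $y_\alpha$ we place a
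$(\mu,\tau_\alpha)$-good scheme $Z_\alpha$ from Proposition
\ref{pro:surface}(b). As $\Nm F$ lies in $\I_{Z_\alpha}^{em_\alpha}$, this
chart contributes at least $e^2q\,\psi_\mu(m_\alpha,d)$ when Lemma
\ref{lem:glue} is applied to $\Nm F$. If $\delta=0$ we take
$\tau_\alpha=\tau/(N-1)$ and a constant map $\varphi$, and we are done.

Assume $\delta>0$. For integers $q'$ and $b$, define $\eta$ and $T$ by
\begin{equation}\label{eq:T}
   \eta=\frac{2\delta q'}{e\mu^2},\qquad
   e(e-1)b+\delta(T+\eta)=\frac{2\delta q'}\mu.
\end{equation}
Increasing $q'$ by one increases $T$ by about $2/\mu$, and increasing $b$
by one decreases it by a constant. So we can choose $q'$ and $b$ with
\begin{equation*}
   0.2\le T-|\tau|\le0.3,\qquad
   a_0e\mu/2\delta\le q-q'=O(\mu).
\end{equation*}
Then $1\le b\le\frac{e-2}e\,q/\mu$, since $2\delta\le(e-1)(e-2)$. Also
$\eta<0.001$, so $|\tau-\eta|<0.2$. By the bounds on $u$ we can choose the
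tilts so that
\begin{equation*}
   \sum\tau_\alpha=\tau-\eta,\qquad\sum|\tau_\alpha|=T-|\tau|.
\end{equation*}

Let $\varphi_0\colon\PP^1\to\Lambda$ be general of degree $b$. Its branch
points differ from those of the normalization of $\Sigma$ over $\Lambda$,
so the fiber product of the two covers is irreducible. Let $\Gamma$ be its
image in $\Aff^1\times C$. The fiber of $\Gamma$ over a general $c$ is
$\mathcal N(\varphi_0(c))$, and
\begin{equation*}
   d(\Gamma)=2\delta,\qquad h(\Gamma)=(e-1)b.
\end{equation*}
Take the $2\delta q'$ points of $\Gamma$ over $q'$ general values of $y$.
With $n=e$ and $\gamma=1$, the equations \eqref{eq:null} are
\eqref{eq:T}, and the other hypotheses of Lemma \ref{lem:curve} hold by
generality. Thus $\hgt\Nm F_0\ge2\delta q'\psi_\mu(m_1,d)$ if $F_0$ has
multiplicity at least $m_1$ at these points.

Finally apply Lemma \ref{lem:rest} with $k=q-q'$. The map $R$ has bounded
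degree, and by (S) we may take $R(\infty)$ general. Add to the marking a
point $y_1$ with $\varphi_0(y_1)=R(\infty)$ and tilt zero. Place the
remaining $k$ values $c_i$ in its chart and put
\begin{equation*}
   \varphi(y)=\varphi_0(y)+R\big((y-y_1)/\eps\big)-R(\infty).
\end{equation*}
This map reduces to $\varphi_0$ in the original coordinate and to $R$ in
the new chart. Its degree is at most $q/\mu-1$ for large $\mu$. Norms
commute with both of these reductions, so the new chart contributes at
least $2\delta k\,\psi_\mu(m_1,d)$. Lemma \ref{lem:glue} and (S) finish
the proof.
\end{proof}

\section{Curves in a family of planes}\label{sec:bundle}

When $\PP^3$ breaks into two $\PP^2$-bundles, a translate of $C$ will
break into $e$ lines in one bundle and a nodal plane curve in the other.
We treat the two cases together. In this section $r=2$.

\subsection{Statement}

Fix distinct numbers $u_1,\dots,u_e$. We consider two types of
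\emph{figures} in $\Aff^1\times\PP^2$.
\begin{enumerate}
   \item[(I)] The $e$ lines $\{c+\kappa u_j\}\times\ell$, where
   $c\in\CC$, $\kappa\in\CC^*$ and $\ell\subset\PP^2$ is a line. A form
   \emph{vanishes to order $m$} on the figure if it has multiplicity at
   least $m$ along each line.
   \item[(II)] The image of $C$ in a plane $\{c\}\times\PP^2$ under a
   linear map with nodal center. A form \emph{vanishes to order $m$} on
   the figure if it has multiplicity at least $m$ along the curve and at
   least $2m$ at its nodes.
\end{enumerate}
Put $\nu_\rI=e$ and $\nu_\rII=e^2-2\delta$, so that
$\nu_\rI+\nu_\rII=\nu$. Fix a type, write $\nu_*$ for the corresponding
number, and put
\begin{equation}\label{eq:AB}
   A=\frac{2e}\mu-\frac{\nu_*}{\mu^2},\qquad
   B=\frac e{\mu^2}-\frac{2\nu_*}{3\mu^3}.
\end{equation}
A tuple of $k$ figures is \emph{$(\mu,w)$-good} if every form of degree
$d$ vanishing to order $m$ on all of them satisfies
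\begin{equation*}
   \deg_wF\ge k(Am-Bd).
\end{equation*}

\begin{pro}\label{pro:bundle}
Let $w=\frac13(-2,1,1)$, and let $\mu=\mu(s)>0$ be such that
$3es/4\mu^2\to1$ as $s\to\infty$. For large $s$, and for either type, $s$
very general figures are $(\mu,w)$-good.
\end{pro}

This will follow by gluing three copies of the next result.

\begin{pro}\label{pro:leaf}
Let $N\in\{1000,1001\}$ and let $\mu$ be sufficiently large. Let the
weight $w$ be within $1/400$ of $\frac1{18}(-8,1,7)$ in every coordinate.
Suppose that, for some integers $p$ and $q$,
\begin{equation}\label{eq:leaf}
   w_0=-NqB,\qquad w_1-w_0=qA/e-(2p+1).
\end{equation}
Then $Nq$ very general figures are $(\mu,w)$-good.
\end{pro}

\begin{proof}[Proof of Proposition \ref{pro:bundle}]
Let $(N_1,N_2,N_3)=(1000,1000,1001)$. These numbers are coprime, so there
are integers $p_i=sA/(6eN_i)+O(1)$ such that $\sum N_i(2p_i+\frac32)$ is
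within $1$ of $sA/e$. Hence there are real numbers $x_i$, within $1/1000$
of $2p_i+\frac32$, with $\sum N_ix_i=sA/e$. Using coprimality again,
choose integers $q_i=ex_i/A+O(1)$ with $\sum N_iq_i=s$.

Define $w^{(i)}$ by \eqref{eq:leaf}. As $s\to\infty$ we have
$N_iq_i/s\to\frac13$ and $sB\to\frac43$, so $w^{(i)}_0\to-\frac49$. Also
$w^{(i)}_1-w^{(i)}_0$ is within $1/1000+o(1)$ of $\frac12$. So Proposition
\ref{pro:leaf} gives a $(\mu,w^{(i)})$-good tuple of $N_iq_i$ figures.
Place the three tuples in the charts of the marking of Lemma
\ref{lem:root}(2), and apply Lemma \ref{lem:glue} and (S).
\end{proof}

For the rest of the section we assume the hypotheses of Proposition
\ref{pro:leaf} and put
\begin{equation*}
   \beta=2p+1+w_1,\qquad\tau=w_2-w_0-1.
\end{equation*}
For large $\mu$ we then have
\begin{equation}\label{eq:bounds}
   0.44\le eNq/\mu^2\le0.45,\qquad p\ge q/\mu-1,\qquad
   |\tau|\le0.18,\qquad0<w_2-w_1\le0.34.
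\end{equation}

\subsection{The auxiliary surfaces}

Let $\mathcal L$ be the space of linear forms $\lambda=\sum f_j(y)X_j$
with $\deg f_1\le2p+1$ and $\deg f_0,\deg f_2\le2p$. A general member has
$\deg_w\lambda=\beta$.

\begin{lem}\label{lem:param}
For general $\lambda\in\mathcal L$ there are vectors
$\bb_0,\bb_1\in\CC[y]^3$ with $\bb_0\times\bb_1=(f_0,f_1,f_2)$, whose
entries have degrees at most $(p,p,p)$ and $(p,p,p+1)$. Put
$M=\bb_0Y_0+\bb_1Y_1$.
\begin{enumerate}
   \item The $j$th entry of $M$ has $\deg_\tau$ at most $w_j+\beta/2$.
   \item The coefficient $\vv_0$ of $y^p$ in $\bb_0$ and the coefficient
   $\vv_1$ of $y^{p+1}$ in $\bb_1$ span the subspace $X_1=0$.
   \item Every linear form in $Y_0,Y_1$ of degree at most $3p$ in $y$
   equals $\lambda'\circ M$ for some $\lambda'\in\mathcal L$.
\end{enumerate}
\end{lem}

\begin{proof}
A syzygy of $(f_0,f_1,f_2)$ with the stated degrees is a solution of
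$3p+2$ linear equations in $3p+3$, respectively $3p+4$, unknowns. So there
are syzygies $\bb_0,\bb_1$ which are independent over $\CC$. If they were
dependent over $\CC(y)$, there would be a nonzero syzygy of degrees at
most $(p-1,p-1,p)$. There is none for $(1,y^{2p+1},y^p)$, hence none for
general $\lambda$. Thus $\bb_0\times\bb_1$ is a nonzero polynomial
multiple of $(f_0,f_1,f_2)$. The middle entry shows that the factor is
constant, and we scale it to $1$. Comparing coefficients of $y^{2p+1}$
gives (2).

The weights of $Y_0$ and $Y_1$ are
\begin{equation*}
   -\tau/2=\beta/2-p+w_0,\qquad\tau/2=\beta/2-p-1+w_2.
\end{equation*}
So (1) follows from $w_2-1\le w_0\le w_1\le w_2$. By (2), the coefficients
of $\lambda'\circ M$ have degrees at most $3p$ and $3p+1$. Such forms make
up a space of dimension $6p+3$. As $\dim\mathcal L=6p+4$ and the kernel of
$\lambda'\mapsto\lambda'\circ M$ is $\CC\lambda$, we get (3).
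\end{proof}

We choose $\bb_0,\bb_1$ as rational functions of $\lambda$. The figures
will lie on surfaces $G_\alpha=0$, for $1\le\alpha\le N'$. Each $G_\alpha$
is an irreducible form of degree $e'$ and comes with a polynomial
$P_\alpha(y)$ of degree $q$. The scheme $P_\alpha=G_\alpha=0$ consists of
$q$ plane curves with $\delta'$ nodes each.

\emph{Type} (I). Here $(N',e',\delta')=(eN,1,0)$. Choose $N$ triples
$(\lambda,P,\kappa)$ with $\lambda\in\mathcal L$, $\deg P=q$ and
$\kappa\in\CC^*$. Each triple gives the $e$ pairs
\begin{equation*}
   G_\alpha=\lambda(y-\kappa u_j),\qquad P_\alpha=P(y-\kappa u_j),
\end{equation*}
and the resulting $eq$ lines form $q$ figures. The surface $G_\alpha=0$ is
parametrized by $M_\alpha=M(y-\kappa u_j)$.

\emph{Type} (II). Here $(N',e',\delta')=(N,e,\delta)$. Choose
$\theta\in\CC$. For each $\alpha$ choose $\lambda\in\mathcal L$, a
polynomial $P_\alpha$, and a linear form $\zeta$ in $z_2,z_3$ of degree at
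most $p$ in $y$. The zero of $\zeta$ defines a map
$\varphi\colon\PP^1\to\Lambda$. Put
\begin{equation*}
   M_\alpha=\bb_0z_0+\bb_1z_1+(0,\theta\zeta,0).
\end{equation*}
For $\theta\ne0$ and general $y$, this is a projection with center
$\varphi(y)$. To find the equation of the image, let $Q(y;S,z_0,z_1)$ be
the norm of $S-\zeta$ under $\pi$. It is monic in the variable $S$ and
homogeneous of degree $e$ in $S,z_0,z_1$. By Cramer's rule there are
linear forms $\ell_0,\ell_1$ in $X_0,X_2$, with coefficients in $\CC[y]$,
such that $\ell_i\circ M_\alpha=f_1z_i$. Since
$\lambda\circ M_\alpha=\theta f_1\zeta$, the image is defined by
\begin{equation*}
   G_\alpha=Q(y;\lambda,\theta\ell_0,\theta\ell_1).
\end{equation*}
This form equals $\lambda^e$ for $\theta=0$, and it always contains the
term $f_1^eX_1^e$. So for general parameters it has no factor in $\CC[y]$.
Its general fiber is an integral curve, hence it is irreducible.

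For both types we have
\begin{equation}\label{eq:degG}
   \deg_wG_\alpha\ge e'\beta.
\end{equation}

\subsection{Restriction to the surfaces}

Say that a form has \emph{orders $(m_\alpha)$} if, for each $\alpha$, it
has multiplicity at least $m_\alpha$ along the curves
$P_\alpha=G_\alpha=0$ and at least $2m_\alpha$ at their nodes. These
curves are reduced local complete intersections, so such a form lies
locally in $(P_\alpha,G_\alpha)^{m_\alpha}$. For a form $F$ of degree $d$
with orders $(m_\alpha)$, write $\psi_\alpha=\psi_\mu(m_\alpha,d)$ and
\begin{align*}
   \Phi_0&=\deg_wF+\tfrac12dw_0-e'q\sum_\gamma\psi_\gamma,\\
   \Phi_\alpha&=\deg_wF+\tfrac12d\beta-qm_\alpha
   -\frac{2\delta'q}{e'}\psi_\alpha-e'q\sum_{\gamma\ne\alpha}\psi_\gamma.
\end{align*}

\begin{lem}\label{lem:restrict}
For very general parameters, $\Phi_0\ge0$ if $X_0\nmid F$, and
$\Phi_\alpha\ge0$ if $G_\alpha\nmid F$.
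\end{lem}

\begin{proof}
The parameter space is irreducible. By (S), we may therefore specialize
the parameters separately for each inequality on a surface.

\emph{The surface $X_0=0$.} Use the tilt $w_2-w_1$. The restriction of $F$
has weighted degree at most $\deg_wF+dw_0/2$. So we need the tuple of
schemes $P_\gamma=G_\gamma=X_0=0$, each of length $e'q$, to be
$(\mu,w_2-w_1)$-good. In type (II) put $\theta=0$. By \eqref{eq:bounds},
Proposition \ref{pro:surface}(b) gives a good scheme $P=\lambda^{e'}=0$
for the tilt $(w_2-w_1)/N'$, and $\lambda$ is the restriction of a member
of $\mathcal L$. Glue $N'$ copies of this scheme. In type (I) we take
$\kappa=1$, and for each triple we mark the points $c+u_j$ with $c$
general. The $e$ copies belonging to a triple are then translates of each
other, as required.

\emph{The surface $G_\alpha=0$, type} (II). Consider the nonzero element
\begin{equation*}
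   F'=(F\circ M_\alpha)/P_\alpha^{m_\alpha}\in H^0(C,\OO_C(d))[y].
\end{equation*}
It has multiplicity at least $m_\alpha$ at the preimages of the nodes, and
it lies in $(P_\gamma,G_\gamma\circ M_\alpha)^{m_\gamma}$ for
$\gamma\ne\alpha$. For $\theta=0$ these ideals are pullbacks under $\pi$.
By Lemma \ref{lem:param}(3) and \eqref{eq:bounds}, the data of Proposition
\ref{pro:nodes} occur in our family. So its inequality holds for $F'$ when
the parameters are very general.

On the cone over $C$, the functions $z_2,z_3$ are homogeneous of degree
one and integral over $\CC[z_0,z_1]$. Hence they have degree at most
$|\tau|/2$ under every extension of the valuation $-\deg_\tau$. As
$p+|\tau|/2\le w_1+\beta/2$, the bound in Lemma \ref{lem:param}(1) holds
for $M_\alpha$ under every such extension. Therefore
\begin{equation*}
   \deg_\tau\Nm F'\le e\big(\deg_wF+\tfrac12d\beta-qm_\alpha\big),
\end{equation*}
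and $\Phi_\alpha\ge0$ follows.

\emph{The surface $G_\alpha=0$, type} (I). Define $F'$ in the same way.
Then $\deg_\tau F'\le\deg_wF+d\beta/2-qm_\alpha$. It suffices to make the
schemes $P_\gamma=G_\gamma\circ M_\alpha=0$, for $\gamma\ne\alpha$, into a
$(\mu,\tau)$-good tuple.

Let $\alpha$ belong to the triple $(\lambda,P,\kappa)$. Shifting the
$u_j$, we may assume that $\alpha$ corresponds to $u_1=0$. Keep $\lambda$
and $P$ very general over $\CC$, and put $\kappa=1/\eps$ in all triples.
Substitute $y/\eps$ for $y$ and $\eps Y_1$ for $Y_1$, which does not
affect goodness. Up to a scalar we now have
\begin{equation*}
   M_\alpha=y^p(\vv_0Y_0+y\vv_1Y_1)+O(\eps).
\end{equation*}
Mark the points $u_2,\dots,u_e$ with tilt zero. In the chart at $u_j$, the
$j$th scheme of our triple reduces to
\begin{equation*}
   P(y')=\lambda(y')(\vv_0Y_0+u_j\vv_1Y_1)=0.
\end{equation*}
By Lemma \ref{lem:param}(2), this is the scheme $P=\lambda=X_1=0$ in other
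linear coordinates. It is $(\mu,0)$-good by Proposition
\ref{pro:surface}(b) and (S).

Put $\tau'=\tau/(e(N-1))$. The same proposition gives a $(\mu,\tau')$-good
scheme $P'=g_0Y_0+g_1Y_1=0$ of length $q$. Let $\xi_0,\xi_1$ be constant
linear forms with $\xi_i(\vv_i)=1$ and $\xi_i(\vv_{1-i})=0$. For each of
the other $N-1$ triples choose a general $c\in\CC$, write
$y'=(y-c)/\eps$, and take the polynomial $P'(y')$ and the linear form
\begin{equation*}
   \eps^{\tau'/2}g_0(y')\xi_0+\eps^{-\tau'/2}g_1(y')\xi_1.
\end{equation*}
Mark the points $c+u_j$ with tilt $\tau'$. Since $|\tau'|<1$, the $j$th
scheme of this triple reduces, in the chart at $c+u_j$, to
$P'=g_0Y_0'+(c+u_j)g_1Y_1'=0$. This is $(\mu,\tau')$-good. The marking is
diagonal and its tilts add up to $\tau$, so gluing finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:leaf}]
Take very general parameters. By (S) it suffices to show that every form
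$F$ of degree $d$ with orders $(m_\alpha)$ satisfies
\begin{equation*}
   \Phi:=\deg_wF+NqBd-\frac{e'}e\,qA\sum_\alpha m_\alpha\ge0.
\end{equation*}
We use induction on $d$. The form $X_0$ vanishes on none of the curves and
at none of the nodes. The same is true of $G_\alpha$ for the curves and
nodes with index $\gamma\ne\alpha$. For the nodes this can be checked at
$\theta=0$, because $\pi(\mathcal N(o))$ has no fixed points as $o$ varies
in $\Lambda$. Moreover $G_\alpha$ has multiplicity one along its own
curves, and at most two at their nodes.

If $X_0$ divides $F$, removing this factor lowers $\Phi$ by $w_0+NqB=0$.
If $G_\alpha$ divides $F$, remove it and replace $m_\alpha$ by
$\max(m_\alpha-1,0)$. By \eqref{eq:degG} and \eqref{eq:leaf} this lowers
$\Phi$ by at least $e'(\beta+NqB-qA/e)=0$. So we may assume that none of
these forms divides $F$. Then Lemma \ref{lem:restrict} gives the result,
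in view of $\mu\ge eN$ and the identity
\begin{equation*}
   \mu\Phi=(\mu-eN)\Phi_0+e'\sum_{\alpha=1}^{N'}\Phi_\alpha.
\end{equation*}

To verify the identity, note that $e'N'=eN$ and
$e'^2-2\delta'=e'\nu_*/e$. On the right, $\deg_wF$ has coefficient $\mu$,
and $m_\alpha$ has coefficient
\begin{equation*}
   -q\Big(2e'-\frac{e'^2-2\delta'}\mu\Big)=-\mu\frac{e'}e\,qA.
\end{equation*}
Using $\beta-w_0=qA/e$, the coefficient of $d$ is
\begin{equation*}
   \frac{Nq}2\Big(A-\mu B+\frac{e\mu-\nu_*}{\mu^2}\Big)=\mu NqB.
   \qedhere
\end{equation*}
\end{proof}

\section{The blowup of $\PP^3$ and its nef cone}\label{sec:blowup}

We now degenerate $\PP^3$ itself and add up the inequalities obtained on
the two components.

\subsection{The lower bound}

By \eqref{eq:t} we have $3es/t^2\to1$. We need numbers $\mu_\rI,\mu_\rII$
with sum $t$, each satisfying
\begin{equation}\label{eq:mu}
   \mu_*^2(3t-2\mu_*)=s(3e\mu_*-\nu_*).
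\end{equation}
For $\mu_\rI=t/2+x$, the difference of the two sides is
\begin{equation*}
   s(\nu_\rI-\nu/2)+(\tfrac32t^2-3es)x-2x^3,
\end{equation*}
which has a zero $x=O(1)$. With $\mu_\rII=t-\mu_\rI$ the two equations
\eqref{eq:mu} add up to \eqref{eq:t}, so both hold. Proposition
\ref{pro:bundle} applies to both numbers. Let $A_*,B_*$ be the
corresponding values of \eqref{eq:AB}, and let $w=\frac13(-2,1,1)$.

\begin{proof}[Proof of Theorem \ref{thm:main1} (i)]
Choose $c\in\CC$ and independent linear forms $l_0,\dots,l_3$ in $z$.
Define a translate of $C$ over $\CC((\eps))$ by
\begin{equation*}
   (x_0:x_1:x_2:x_3)=(l_0:cl_0+\eps l_1:l_2:l_3).
\end{equation*}
Take $s$ such translates with very general data. By (S) it suffices to
prove $D\ge tm$ for a homogeneous polynomial $G$ of degree $D$ over
$\CC((\eps))$ with multiplicity at least $m$ along them. Let $G_\rII$ be
the reduction of $G$, and let $G_\rI$ be the reduction of
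$G(\eps x_0,\eps x_1,x_2,x_3)$.

Let $d_\rII$ be the degree of $G_\rII$ in $x_2,x_3$, and $d_\rI$ the
degree of $G_\rI$ in $x_0,x_1$. Concavity, as in Lemma \ref{lem:glue},
gives $D-d_\rII\ge d_\rI$. Define forms of degrees $d_\rII$ and $d_\rI$ by
\begin{align*}
   F_\rII&=G_\rII(X_0,yX_0,X_1,X_2)/X_0^{D-d_\rII},\\
   F_\rI&=G_\rI(X_1,X_2,X_0,yX_0)/X_0^{D-d_\rI}.
\end{align*}
The coefficient of $X_0^j$ in $F_*$ has degree at most $D-d_*+j$ in $y$.
Hence $\deg_wF_*\le D-\frac23d_*$.

\emph{The plane curves.} At $\eps=0$ a translate becomes a nodal curve in
the plane $x_1=cx_0$, and $G_\rII$ has multiplicity at least $m$ along it.
Consider a node, in the fourfold $\PP^3\times\operatorname{Spec}
\CC[[\eps]]$. The two branches sweep out two smooth formal surfaces. They
are transverse, because the branches have distinct tangents and $l_1/l_0$
takes distinct values on them. In suitable formal coordinates $G$
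therefore lies in
\begin{equation*}
   (\xi_1,\xi_2)^m\cap(\xi_3,\xi_4)^m=(\xi_1,\xi_2)^m(\xi_3,\xi_4)^m.
\end{equation*}
So $G_\rII$ has multiplicity at least $2m$ at the node. (For $m=1$ this is
the familiar embedded point of \cite[III.9.8.4]{Har1977}.) The nodes avoid
$x_0=0$, and thus $F_\rII$ vanishes to order $m$ on $s$ very general
figures of type (II).

\emph{The lines.} Let $z^{(1)},\dots,z^{(e)}\in C$ be the zeros of $l_0$.
After rescaling $x_0,x_1$, the points near $z^{(j)}$ at which $l_0/l_2$ is
a constant multiple of $\eps$ specialize to the points of the line
\begin{equation*}
   x_3=\frac{l_3}{l_2}(z^{(j)})\,x_2,\qquad
   x_1=cx_0+\frac{l_1}{l_2}(z^{(j)})\,x_2.
\end{equation*}
So $G_\rI$ has multiplicity at least $m$ along these $e$ lines, and
$F_\rI$ along the corresponding lines in $\Aff^1\times\PP^2$. Fix general
$l_0,l_2,l_3$ and put $u_j=(l_3/l_2)(z^{(j)})$. Letting $l_1$ become a
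multiple of $l_2$, and replacing $l_3$ by linear combinations of $l_2$ and
$l_3$, specializes the $e$ lines to a general figure of type (I). By (S),
the inequality of Proposition \ref{pro:bundle} holds for $F_\rI$ too.

We have shown that, for both types,
\begin{equation*}
   D+(sB_*-\tfrac23)d_*\ge sA_*m.
\end{equation*}
Equation \eqref{eq:mu} gives $\mu_*^2(sB_*-\frac23)=2\mu_\rI\mu_\rII-es$.
This is independent of the type, and it is positive for large $s$.
Multiply the two inequalities by $\mu_*^2$, add them, and use
$d_\rI+d_\rII\le D$. The result is
\begin{equation*}
   (t^2-es)D\ge s(2et-\nu)m=(t^2-es)\,tm,
\end{equation*}
where the equality is \eqref{eq:t}. As $t^2>es$, we get $D\ge tm$. All
lower bounds imposed on $s$ depend only on $e$ and $\delta$, and $\delta$
is bounded in terms of $e$.
\end{proof}

\subsection{Asymptotic cohomology}

Fix a large $s$, so that in particular $t>e+1$. Let $\I$ be the ideal
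sheaf of $C_1\cup\dots\cup C_s$. A smooth curve of degree $e$ is cut out
by surfaces of degree $e$, so $(\I^j/\I^{j+1})(D)$ is globally generated
for $D\ge ej$. Its $h^1$ is then at most $sg(j+1)$. In the range
$D\ge em$, this and Riemann--Roch give
\begin{equation}\label{eq:chi}
   \chi(\I^m(D))=\tfrac16(D^3-3esDm^2+\nu sm^3)+O(D^2),
\end{equation}
together with $h^2(\I^m(D))=O(D^2)$ and $h^3(\I^m(D))=0$.

\begin{proof}[Proof of Theorem \ref{thm:main1} (ii)]
If $D/m$ is a fixed rational number greater than $t$, the leading term of
\eqref{eq:chi} is positive. So $\I^m(D)$ has sections for large $m$, and
$\widehat\alpha\le t$. Part (i) gives the opposite inequality.
\end{proof}

For a line bundle $L$ on $X$, put
$\widehat h^i(L)=\limsup6h^i(nL)/n^3$. These functions extend continuously
and homogeneously to real classes. We use the criterion of de
Fernex--K\"uronya--Lazarsfeld \cite{dFKL2007}: if there is a very ample
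$L'$ with $\widehat h^i(L-\theta L')=0$ for all $i>0$ and all sufficiently
small $\theta\ge0$, then $L$ is ample.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $D\ge tm$ and put $m'=\lfloor D/t\rfloor+1$. By Theorem
\ref{thm:main1}, the sheaf $\I^{m'}(D)$ has no sections. Its Euler
characteristic is $O(D^2)$ by \eqref{eq:t} and \eqref{eq:chi}, so its
$h^1$ is $O(D^2)$. The exact sequence
\begin{equation*}
   H^1(\I^{m'}(D))\to H^1(\I^m(D))\to H^1\big((\I^m/\I^{m'})(D)\big)
\end{equation*}
then shows that $h^1(\I^m(D))=O(D^2)$. Since
$H^i(X,DH-mE)=H^i(\I^m(D))$, we get $\widehat h^i(xH-E)=0$ for all $i>0$
and $x\ge t$. Apply the criterion with $L'=nH-E$ for large $n$. It shows
that $xH-E$ is ample for every rational $x>t$. Hence $tH-E$ is nef. Its
cube is $t^3-3est+\nu s=0$, which proves (a).

We have $(tH-E)^2H=t^2-es$ and $(tH-E)^2E_i=2et-\nu=t(t^2-es)/s$.
Intersecting $(tH-E)^2$ with the strict transform of a surface gives (b).

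Finally, if $x^3-3esx+\nu s$ is reducible over $\mathbb Q$, it has an
integer root $x$. Then $3ex-\nu$ divides $x^3$, and hence divides $\nu^3$.
This leaves finitely many values of $x$, and each determines $s$. So $t$
has degree three for large $s$. By (a), the plane spanned by $H$ and $E$
meets the nef cone in a cone with the irrational edge $\RR_{\ge0}(tH-E)$.
This proves (c).
\end{proof}

\end{document}
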